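\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\bi}{\mathbf{i}}

\title{Isometric Minimal Tori in the Three-Sphere\\ That Are Not Congruent}
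\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Ramanathan, a closed surface with a given metric has only finitely many isometric minimal immersions into the three-sphere, up to congruence.
We show that the metric nevertheless does not determine the surface: there are pairs of isometric minimal tori, neither of them a multiple cover, whose images are not congruent.
Such pairs come in families of arbitrarily large dimension.
For mean curvature $1/\sqrt3$ we find six isometric tori, so the bound of two that Lawson and Tribuzy proved for nonconstant mean curvature fails when the mean curvature is constant.
The mean curvatures for which a torus need not be determined by its metric form a countable dense set.
The examples are obtained by opening symmetric configurations of double points on spectral curves along period-preserving deformations.
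\end{abstract}

\section{Introduction}

The first rigidity question about a minimal surface is whether it is determined by its induced metric.
Locally it is not, because a simply connected minimal surface in $\bbS^3$ belongs to a circle of isometric minimal surfaces, its associated family~\cite{Lawson}.
For a closed surface most members of this family fail to close up, and Ramanathan~\cite{Ramanathan} proved that only finitely many noncongruent ones do.
This leaves the question of whether two different closed minimal surfaces in $\bbS^3$ can be isometric.
Covers of the Clifford torus give isometric immersions that differ as maps, but they have the same image.
We therefore ask for immersions whose images are not congruent, and which are \emph{primitive}, meaning that no two disjoint nonempty open sets have the same image.
To our knowledge no such pair was known in any genus.

We show that such pairs exist.
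For every $n\geq1$ there is a $(4n-2)$-dimensional family of conformal metrics on a square torus, each of which has two primitive isometric minimal immersions into $\bbS^3$ with noncongruent images (Theorem~\ref{thm:minimal}).
On a hexagonal torus the same construction gives six isometric tori of constant mean curvature (CMC) $H=1/\sqrt3$, and three isometric tori for a dense set of $H$ (Theorem~\ref{thm:cmc}).
A restriction on $H$ is necessary: for all but countably many $H$, isometric tori in $\bbS^3$ with mean curvature $H$ have congruent images (Theorem~\ref{thm:countable}).

The difficulty is that the problem is overdetermined.
A CMC torus is described by a spectral curve, a point of its isospectral set, and two Sym points at which closing conditions hold.
For fixed $H$ there are as many conditions as there are parameters in the curve and the Sym points.
A second immersion contributes one further parameter and four further conditions.
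We impose a dihedral symmetry on the spectral curve that carries the first pair of Sym points to the second, so that the additional conditions hold automatically.
If the metric shared this symmetry, then the two tori would be congruent.
But the closing conditions do not depend on the point of the isospectral set, and we choose that point so that the symmetry is broken.

To produce the symmetric curves we use the method of Ogilvie~\cite{Ogilvie}, which builds on~\cite{GS,HOS}.
He shows that, under a nondegeneracy condition, the isoperiodic sets of spectral curves cross the curves with any number of double points on the unit circle transversally~\cite[Theorem~3.3]{Ogilvie}.
He also shows that the two periods of a double point can be prescribed by moving the point and deforming the curve at fixed conformal type~\cite[Lemma~4.2]{Ogilvie}.
Both features matter here, since the symmetry fixes the conformal type and forces four or six double points to open at once.
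Sym points are not treated in~\cite{Ogilvie}.
We prove the symmetric versions of these two results directly, using a local normal form at a double point.

The earlier work related to our question falls into three groups.
The first concerns minimal submanifolds of spheres.
Dajczer and Gromoll~\cite{DG} proved that complete minimal hypersurfaces of dimension at least four in a sphere are determined by their metric, and Vlachos~\cite{Vlachos} extended Ramanathan's theorem to surfaces in $\bbS^4$ with nontrivial normal bundle.
The second is Bonnet's problem of whether the metric and the mean curvature function determine a closed surface.
Lawson and Tribuzy~\cite{LT} proved that in a three-dimensional space form there are at most two such surfaces if the mean curvature is not constant.
Bobenko, Hoffmann and Sageman-Furnas~\cite{BHS} constructed pairs of tori in $\R^3$ that attain this bound.
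For constant mean curvature in $\R^3$ there are the finiteness results of Smyth and Tinaglia~\cite{ST}.
The third group constructs single tori of high spectral genus from curves with double points, in $\R^3$~\cite{EKT,Jaggy} and in $\bbS^3$~\cite{Carberry,CSa}.
The closest of these to our work is Carberry's construction~\cite{Carberry} of families of minimal tori of every dimension, which uses a reflection symmetry of the spectral curve and gives rectangular conformal types.

Section~\ref{sec:background} states the standard results that we use.
Section~\ref{sec:curves} introduces the symmetric curves, and Section~\ref{sec:opening} makes their periods rational.
Section~\ref{sec:solutions} finds solutions without symmetry, Section~\ref{sec:tori} constructs the tori, and Section~\ref{sec:countable} proves countability.

\subsection{Background}
\label{sec:background}

We refer to~\cite{PS,Hitchin,Bobenko} and~\cite[Section~2]{HKS} for the following material.
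Let $u\colon\C\to\R$ solve the sinh-Gordon equation $2u_{z\bar z}+\sinh2u=0$.
Then for every $\lambda\in\C^\times$ the equation $\dd F_\lambda=F_\lambda\alpha_\lambda$, where
\begin{equation}
\label{eq:alpha}
\alpha_\lambda=\frac12
\begin{pmatrix}
u_z\dd z-u_{\bar z}\dd\bar z & \lambda^{-1}e^u\dd z+e^{-u}\dd\bar z\\
-e^{-u}\dd z-\lambda e^u\dd\bar z & -u_z\dd z+u_{\bar z}\dd\bar z
\end{pmatrix},
\end{equation}
has a solution with $F_\lambda(0)=1$.
It is holomorphic in $\lambda$, real analytic in $z$, and lies in $\mathrm{SU}(2)=\bbS^3$ for $\lambda\in\bbS^1$.
Fix $\vartheta\in(0,\pi)$.
For $\beta\in\bbS^1$ put
\begin{equation}
\label{eq:sym}
f_\beta=F_{\lambda_1}F_{\lambda_2}^{-1}\colon\C\to\bbS^3,
\qquad
\lambda_1=\beta e^{-i\vartheta},\quad\lambda_2=\beta e^{i\vartheta}.
\end{equation}
We call $\lambda_1,\lambda_2$ the \emph{Sym points}.
With $\bi=\diag(i,-i)$, the map $F_{\lambda_1}\bi F_{\lambda_2}^{-1}$ is a unit normal of $f_\beta$.
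Differentiation gives the fundamental forms and the Gauss curvature
\begin{equation}
\label{eq:forms}
\mathrm{I}=\sin^2\vartheta\,e^{2u}|\dd z|^2,
\qquad
\mathrm{II}=\cot\vartheta\;\mathrm{I}+\sin\vartheta\,\Real(\bar\beta\,\dd z^2),
\qquad
K=\frac{1-e^{-4u}}{\sin^2\vartheta}.
\end{equation}
So the $f_\beta$ are isometric immersions with mean curvature $H=\cot\vartheta$.

Every period of $f_\beta$ is a period of $u$.
If $\gamma$ is a period of $u$, then $f_\beta(z+\gamma)=F_{\lambda_1}(\gamma)f_\beta(z)F_{\lambda_2}(\gamma)^{-1}$.
A rotation of $\bbS^3$ that fixes a surface pointwise is trivial, so $\gamma$ is a period of $f_\beta$ if and only if
\begin{equation}
\label{eq:closing}
F_{\lambda_1}(\gamma)=F_{\lambda_2}(\gamma)=\pm1.
\end{equation}

Let $a$ be a polynomial of degree $2g\geq2$ with simple roots, with $a(0)=1$, and with $\lambda^{-g}a>0$ on $\bbS^1$.
Its \emph{spectral curve} $\Sigma_a$ is the compact curve $\nu^2=\lambda a(\lambda)$ of genus $g$.
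Consider the matrices
\begin{equation}
\label{eq:xi}
\xi=\begin{pmatrix}A&\lambda^{-1}B\\ C&-A\end{pmatrix},
\qquad
A(\lambda)=-\lambda^{g-1}\overline{A(1/\bar\lambda)},
\qquad
C(\lambda)=-\lambda^{g}\,\overline{B(1/\bar\lambda)},
\end{equation}
where $A$ and $B$ are polynomials of degree at most $g-1$ and $g$, and $B(0)>0$.
The \emph{isospectral set} $\calI(a)$ consists of those with $\lambda\det\xi=a$, or equivalently
\begin{equation}
\label{eq:isospectral}
|A|^2+|B|^2=\lambda^{-g}a\quad\text{on }\bbS^1.
\end{equation}
We use two standard theorems, the second only in Section~\ref{sec:countable}.
\begin{itemize}
\item[(S1)]
Each $\xi\in\calI(a)$ is the value at $z=0$ of a unique map $\xi(z)$ from $\C$ to $\calI(a)$ with $\dd\xi=[\xi,\alpha_\lambda]$, where $\alpha_\lambda$ is formed from $u=\log B(0)$.
This function $u=u_\xi$ solves the sinh-Gordon equation and has $2u_z=A(0)$.
Thus $\C$ acts on $\calI(a)$ by the flows of two commuting real analytic vector fields, and $\xi(z)=F_\lambda(z)^{-1}\xi F_\lambda(z)$.
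\item[(S2)]
Let $u$ be any solution with linearly independent periods $\gamma_1,\gamma_2$.
Then there is a polynomial $a$ of some degree $2g\geq0$, whose roots are simple and lie outside $\bbS^1\cup\{0\}$, such that the simultaneous eigenvalues $\mu_1,\mu_2$ of $F_\lambda(\gamma_1),F_\lambda(\gamma_2)$ are holomorphic functions on $\Sigma_a\setminus\{0,\infty\}$.
They are inverted by $\nu\mapsto-\nu$, and $\dd\log\mu_k=b_k\,\dd\lambda/(\lambda\nu)$ for polynomials $b_k$ of degree $g+1$ with $b_k(0)\neq0$.
The values of $b_2/b_1$ at $0$ and $\infty$ are $\gamma_2/\gamma_1$ and $\bar\gamma_2/\bar\gamma_1$.
\end{itemize}

\section{Symmetric Spectral Curves and Their Periods}
\label{sec:curves}

In this section we describe a family of spectral curves with the symmetry of the square or of the hexagonal lattice.
The family includes curves with nodes, that is, ordinary double points, on $\bbS^1$.
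Lemma~\ref{lem:integral} constructs an abelian integral $p$ on each curve.
Lemma~\ref{lem:normal form} gives a local normal form for $p$, which shows that its periods are analytic across the nodal curves.

Fix $m\in\{2,3\}$ and put $\epsilon=e^{\pi i/m}$.
Let $G$ be the group of order $4m$ that acts on $\C$ and is generated by multiplication by $\epsilon$ and by complex conjugation.
We use the variables
\[
\lambda=\zeta^2,\qquad w=\lambda^m,\qquad x=w+w^{-1}.
\]
The sector $\calS=\{0<\arg\zeta<\pi/(2m)\}$ is a fundamental domain for $G$.
The function $x$ maps it biholomorphically onto $\C\setminus\{x\in\R\mid|x|\geq2\}$.
In this coordinate the arc $\calS\cap\bbS^1$ is $(-2,2)$, and $\zeta\mapsto1/\bar\zeta$ is complex conjugation.

\begin{definition}
\label{def:U}
For $n\geq0$ and $(e,t)\in(-2,2)^n\times\R^n$, put $R_j=(x-e_j)^2+t_j$ and let $J_j$ be the segment joining the roots of $R_j$.
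Let $\calU^n$ be the open set of those $(e,t)$ for which the $J_j$ are pairwise disjoint and lie in $x(\calS)$.
The \emph{slits} are the $4mn$ components of the preimages of the $J_j$ in the $\zeta$-sphere, and $\Omega$ is their complement.
\end{definition}

Let $\sqrt{R_j}$ be the branch on $\C\setminus J_j$ that is asymptotic to $x$, and put
\[
r=\prod_{j=1}^n\sqrt{R_j},\qquad a=w^{2n}\prod_{j=1}^nR_j,\qquad \nu=\zeta w^nr,\qquad g=2mn.
\]
Then $a$ is a polynomial in $\lambda$ of degree $2g$ with $a(0)=1$, and $\nu^2=\lambda a$.
If all $t_j>0$, then $a$ has simple roots and $\lambda^{-g}a>0$ on $\bbS^1$.
In this case $\zeta\mapsto(\lambda,\nu)$ identifies $\Omega$ with the complement of $g$ disjoint loops in $\Sigma_a$, which we take as $A$-cycles.
If $t_j=0$, then the slits over $J_j$ are points, and $a$ has $2m$ corresponding double roots on $\bbS^1$.

\begin{lemma}
\label{lem:integral}
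Consider a point of $\calU^n$ with all $t_j\geq0$.
For all $(e,t)$ near it there is a unique real polynomial $b$ of degree at most $2n$, with $b(0)=1$, such that
\begin{equation}
\label{eq:dp}
\dd p=-\frac{b(w)}{w^nr}\,\frac{\dd\zeta}{\zeta^2}=-\frac{b(w)\,\dd\lambda}{2\lambda\nu}
\end{equation}
has integral zero around every slit.
It depends real analytically on $(e,t)$.
\end{lemma}

\begin{proof}
The form is multiplied by $\epsilon^{-1}$ under $\zeta\mapsto\epsilon\zeta$ and is conjugated under $\zeta\mapsto\bar\zeta$.
So it suffices to consider the $n$ slits in $\calS$.
They give $2n$ real linear equations, analytic in $(e,t)$, for the $2n$ unknown coefficients of $b$.
We must show that at the given point a solution with $b(0)=0$ vanishes.
If $t_j=0$, then the $j$-th condition is the vanishing of the residue at a simple pole.
So $b$ is divisible by $w\sqrt{R_j}=w^2-e_jw+1$, and we may cancel this factor.
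Hence we may assume that all $t_j>0$.
Then the form is a holomorphic differential on $\Sigma_a$ with vanishing $A$-periods, and so it is zero.
\end{proof}

The form~\eqref{eq:dp} has no residue at $\zeta=0$ and is holomorphic at $\zeta=\infty$.
Let $p$ be its primitive on $\Omega$ with $p(\infty)=0$, and put $p^*(\zeta)=p(1/\zeta)$.
Then
\begin{equation}
\label{eq:p symmetry}
p(\epsilon\zeta)=\epsilon^{-1}p(\zeta),\qquad p(\bar\zeta)=\overline{p(\zeta)},\qquad p^*=\bar p\ \text{ on }\bbS^1\cap\Omega.
\end{equation}
In particular $p$ and $p^*$ are odd, and at $\zeta=0$ we have
\begin{equation}
\label{eq:p expansion}
p=\zeta^{-1}+O(\zeta),\qquad p^*=\kappa\zeta+O(\zeta^3)
\end{equation}
for some $\kappa\in\R$.
Moreover $\dd p^*=b^*(w)\,\dd\zeta/(w^nr)$, where $b^*(w)=w^{2n}b(1/w)$ is monic of degree $2n$.
By uniqueness, $p$ does not change if a pair $(e_j,t_j)$ with $t_j=0$ is omitted.

\begin{lemma}
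\label{lem:normal form}
Near the slit $J_j$ in $\calS$ we have
\begin{equation}
\label{eq:normal form}
p=P_j+h\sqrt{R_j},\qquad p^*=\bar P_j+h^*\sqrt{R_j},
\end{equation}
where $P_j\in\C$, the function $h$ is holomorphic in $x$ on a neighborhood of $J_j$, and $h^*(x)=\overline{h(\bar x)}$.
Both $P_j$ and $h$ depend real analytically on $(e,t)$.
\end{lemma}

\begin{proof}
If $t_j=0$, then $p$ is holomorphic at $e_j$ and we take $P_j=p(e_j)$.
Otherwise the boundary values of $\dd p$ on the two sides of $J_j$ are opposite.
So the boundary values of $p$ have a constant sum $2P_j$, and $p$ takes the value $P_j$ at both endpoints.
Then $h=(p-P_j)/\sqrt{R_j}$ is bounded and has equal boundary values, so it extends holomorphically.
In both cases $2\pi iP_j=\oint p\,\dd x/\sqrt{R_j}$, over a fixed loop around $J_j$.
This formula, together with Cauchy's formula for $h$ on the same loop, proves the analytic dependence.
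The statement for $p^*$ follows from $p^*(\zeta)=\overline{p(1/\bar\zeta)}$.
\end{proof}

By~\eqref{eq:p symmetry} there is a similar expression at every slit, and the constants that occur form the $G$-orbits of $P_1,\dots,P_n$.
We write $\Pi$ for the additive group generated by these constants.

\section{Opening an Orbit of Nodes}
\label{sec:opening}

The aim of this section is to find, for every $n\geq1$, a nonsingular curve for which $\Pi$ is a lattice.
Lemma~\ref{lem:isoperiodic} shows that the isoperiodic sets in our family are curves that open an orbit of nodes to first order.
It corresponds to~\cite[Theorem~3.3 and Lemma~3.5]{Ogilvie}.
Lemma~\ref{lem:marked point} corresponds to the first step in the proof of~\cite[Lemma~4.2]{Ogilvie}.
We use it here to place nodes, and again in Section~\ref{sec:tori} to place Sym points.

We call $(e,t)\in\calU^n$ \emph{regular} if all $t_j>0$ and the polynomials $b$ and $b^*$ have no common root.
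This is an open condition, and it holds for $n=0$.
We introduce a scale $s>0$ and put
\[
q=sp,\qquad q^*=sp^*,\qquad W=s^2\kappa\in\R,\qquad \Phi=(sP_1,\dots,sP_n)\in\C^n.
\]
Thus $(W,\Phi)$ is a function of $(s,e,t)$, and its domain and target both have real dimension $2n+1$.
The level sets of $\Phi$ are the \emph{isoperiodic sets}.
In this section a prime denotes $\dd/\dd x$, and a dot denotes a derivative in the parameters at fixed $\zeta$.

\begin{lemma}
\label{lem:isoperiodic}
Let $s>0$, and suppose that $(e,t)\in\calU^n$ satisfies one of the following conditions.
\begin{itemize}
\item[(a)] It is regular.
\item[(b)] It has $t_n=0$, it becomes regular when $(e_n,t_n)$ is omitted, and the Wronskian $D=p'(p^*)''-(p^*)'p''$ does not vanish at $e_n$.
\end{itemize}
Then $(W,\Phi)$ is a local diffeomorphism at $(s,e,t)$.
So the isoperiodic set is locally a curve with parameter $W$, and along it
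\begin{equation}
\label{eq:whitham}
\dot q\,\dd q^*-\dot q^*\,\dd q=\frac{\dd\zeta}{\zeta}.
\end{equation}
In case (b) we have $\dot t_n\neq0$, and the nearby points with $t_n>0$ are regular.
\end{lemma}

\begin{proof}
Take a vector in the kernel of $\dd\Phi$ and put $\omega=\dot q\,\dd q^*-\dot q^*\,\dd q$.
Near the slit $J_j$ write $R=R_j$ and $y=x-e_j$, and absorb the factor $s$ into $h$.
Since the derivative of $sP_j$ vanishes, Lemma~\ref{lem:normal form} gives
\begin{equation}
\label{eq:local}
\sqrt R\,\dot q=R\dot h+\tfrac12\dot Rh,\qquad \sqrt R\,q'=Rh'+yh,\qquad \dot R=\dot t_j-2y\dot e_j,
\end{equation}
and likewise for $q^*$.
In $\omega$ the terms that contain $1/R$ cancel, which leaves
\begin{equation}
\label{eq:omega local}
\frac{\omega}{\dd x}=R\big(\dot h(h^*)'-\dot h^*h'\big)+y\big(\dot hh^*-\dot h^*h\big)+\tfrac12\dot R\big(h(h^*)'-h^*h'\big).
\end{equation}
Hence $\omega$ extends holomorphically across the slits in $\calS$, and by symmetry across all slits.
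By~\eqref{eq:p expansion} it has at most simple poles at $0$ and $\infty$, and its residue at $0$ is $\dot W$.
Therefore $\omega=\dot W\,\dd\zeta/\zeta$.
In case (b) we have $h(h^*)'-h^*h'=\frac12s^2D$ at $e_n$, so the value of~\eqref{eq:omega local} there is $\frac14s^2D\,\dot t_n$.
Thus in this case $\dot t_n=0$ if and only if $\dot W=0$.

We next suppose that $\dot W=0$ and show that the vector vanishes.
As $\omega=0$, we may define
\[
X=\frac{\dot q}{\partial_\zeta q}=\frac{\dot q^*}{\partial_\zeta q^*}.
\]
By~\eqref{eq:local} this extends meromorphically across the slits.
We claim that it has no poles in $\C^\times$.
Away from the slits, the numerators are holomorphic and the denominators have no common zero.
On a slit with $t_j>0$ the same is true after multiplying both by $\sqrt R$, because $\sqrt R\,q'$ and $\sqrt R\,(q^*)'$ are the products of $b$ and $b^*$ with nonvanishing functions.
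At a node in case (b) we have $\dot t_n=0$, so $\dot q=y\dot h-\dot e_nh$ and $\dot q^*$ are holomorphic.
The denominators do not both vanish there, since $D\neq0$.
This proves the claim.

By~\eqref{eq:p expansion}, the first expression for $X$ is $-(\dot s/s)\zeta+O(\zeta^3)$ at $0$, and the second is $(\dot s/s)\zeta+O(\zeta^{-1})$ at $\infty$.
So $X/\zeta$ is a constant that equals both $-\dot s/s$ and $\dot s/s$.
It follows that $\dot s=0$ and $\dot q=\dot q^*=0$.
If $t_j>0$, then~\eqref{eq:local} now gives $\dot Rh=\dot Rh^*=0$ at both roots of $R$.
At these roots $h$ and $h^*$ do not both vanish, since $\sqrt R\,q'=yh$ and $\sqrt R\,(q^*)'=yh^*$ there.
So $\dot R=0$, that is, $\dot e_j=\dot t_j=0$.
In case (b), the equations $\dot e_nh=\dot e_nh^*=0$ at $e_n$ give $\dot e_n=0$.
Hence $\dd(W,\Phi)$ is injective, and so it is invertible.
Taking $\dot W=1$ gives~\eqref{eq:whitham}, and $\dot t_n\neq0$ in case (b).

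Finally, in case (b) the only common roots of $b$ and $b^*$ are the two conjugate roots of $w^2-e_nw+1$.
For nearby parameters, a common root therefore gives a point of $\calS$ near $e_n$ at which
\[
Rh'+yh=R(h^*)'+yh^*=0.
\]
Since $h(h^*)'-h^*h'\neq0$ there, we get $R=y=0$, which is impossible if $t_n>0$.
\end{proof}

\begin{lemma}
\label{lem:marked point}
Along the isoperiodic curve through a regular point, the map $(W,\theta)\mapsto q(e^{i\theta})\in\C$ is a local diffeomorphism wherever $e^{i\theta}\in\Omega$.
\end{lemma}

\begin{proof}
On $\bbS^1$ we have $q^*=\bar q$.
Evaluating~\eqref{eq:whitham} on $\partial_\theta$ gives $\dot q\,\overline{\partial_\theta q}-\overline{\dot q}\,\partial_\theta q=i$.
So $\dot q$ and $\partial_\theta q$ are linearly independent over $\R$.
\end{proof}

\begin{theorem}
\label{thm:curves}
For every $n\geq1$ there is a regular $(e,t)\in\calU^n$ for which $\Pi$ is a lattice in $\C$.
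\end{theorem}

\begin{proof}
We show by induction on $n\geq0$ that there are a regular point and a scale $s$ for which all entries of $\Phi$ are nonzero elements of the imaginary quadratic field $\Q(\epsilon)$.
For $n\geq1$ the group $s\Pi$ is then a nonzero finitely generated subgroup of $\Q(\epsilon)$ that is invariant under $\epsilon$, and so it is a lattice.

There is nothing to prove for $n=0$.
Suppose we have such a point for $n$.
The function $\dd p^*/\dd p=-\lambda b^*/b$ is rational and nonconstant, and $D=(p')^2(\dd p^*/\dd p)'$.
So there is $\zeta_0\in\calS\cap\bbS^1\cap\Omega$ at which $D\neq0$.
The field $\Q(\epsilon)$ is dense in $\C$.
By Lemma~\ref{lem:marked point}, after a small change of $\zeta_0$ and a small move along the isoperiodic curve, we also have $q(\zeta_0)\in\Q(\epsilon)\setminus\{0\}$.
Put $e_{n+1}=x(\zeta_0)$ and $t_{n+1}=0$.
This leaves $p$ unchanged and appends the entry $q(\zeta_0)$ to $\Phi$.
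By case (b) of Lemma~\ref{lem:isoperiodic}, there are regular points of $\calU^{n+1}$ with the same value of $\Phi$.
\end{proof}

\begin{example}
Let $m=2$.
For $n=0$ we have $p=1/\zeta$, and the choice $s=\sqrt5$, $\zeta_0=(2+i)/\sqrt5$ gives $q(\zeta_0)=2-i$.
The nodal curve has $a=(\lambda^4+\frac{14}{25}\lambda^2+1)^2$.
Opening its four nodes gives a one-parameter family of curves of genus $4$ with $s\Pi=\Z[i]$.
The simplest of our pairs of minimal tori have their spectral curves in this family.
\end{example}

\section{Solutions without Symmetry}
\label{sec:solutions}

In this section we fix $n\geq1$ and a regular point of $\calU^n$ for which $\Pi$ is a lattice.
Its dual lattice is
\[
\Lambda=\{\gamma\in\C\mid\Real(\gamma P)\in\pi\Z\text{ for all }P\in\Pi\}.
\]
It is invariant under $G$.
So it is square for $m=2$ and hexagonal for $m=3$, and $G$ is its full group of linear isometries.
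Lemma~\ref{lem:monodromy} shows that $\Lambda$ is the period lattice of every $u_\xi$ and computes the monodromy.
Lemmas~\ref{lem:injective} and~\ref{lem:monodromy} are familiar from finite type theory, and we include proofs in our normalization.
Lemma~\ref{lem:asymmetric} then finds solutions that have no other symmetries.

To work near $\lambda=0$ we conjugate all matrices by $\diag(\zeta,1)$, and call this the \emph{$\zeta$-gauge}.
It multiplies upper right entries by $\zeta$ and lower left entries by $\zeta^{-1}$.
Since $a(0)=1$ gives $C(0)=-e^{-u}$, in this gauge
\begin{equation}
\label{eq:gauge}
\alpha_\lambda=\frac{E\,\dd z}{2\zeta}+O(1),\qquad \xi=\frac{E}{\zeta}+O(1),\qquad
E=\begin{pmatrix}0&e^u\\-e^{-u}&0\end{pmatrix}.
\end{equation}

\begin{lemma}
\label{lem:injective}
The map $\xi\mapsto u_\xi$ is injective on $\calI(a)$.
\end{lemma}

\begin{proof}
Suppose that $\xi\neq\tilde\xi$ give the same solution.
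Then $\chi=\xi(z)-\tilde\xi(z)$ satisfies $\dd\chi=[\chi,\alpha_\lambda]$.
Let $\zeta^k\chi_k$ be its lowest term in the $\zeta$-gauge.
By~\eqref{eq:gauge}, $\chi_k$ commutes with $E$.
As it is trace free, $\chi_k=cE$ for a function $c\not\equiv0$.
Then $\tr\big(\chi(\xi+\tilde\xi)\big)$ has the lowest term $-4c\,\zeta^{k-1}$.
But this trace equals $\tr\xi^2-\tr\tilde\xi^2=0$.
\end{proof}

For $\gamma\in\C$ we put $\psi_\gamma=\frac12(\gamma p+\bar\gamma p^*)$.
This is an odd function on $\Omega$, and it equals $\Real(\gamma p)$ on $\bbS^1\cap\Omega$.

\begin{lemma}
\label{lem:monodromy}
For every $\xi\in\calI(a)$, the set of periods of $u_\xi$ is $\Lambda$.
For $\gamma\in\Lambda$ we have
\begin{equation}
\label{eq:monodromy}
F_\lambda(\gamma)=\pm\Big(\cos\psi_\gamma+\sin\psi_\gamma\,\frac{\lambda\xi}{\nu}\Big),
\end{equation}
with a sign that does not depend on $\lambda$.
\end{lemma}

\begin{proof}
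We first describe $F_\lambda(\gamma)$ near $\zeta=0$ for any $\gamma\in\C$, in the $\zeta$-gauge.
The matrix $\lambda\xi(z)/\nu=E+O(\zeta)$ has square $-1$.
For $z$ in the segment $[0,\gamma]$ we write it as $T(z)\,\bi\,T(z)^{-1}$, where $T$ is smooth in $z$, and is holomorphic and invertible at $\zeta=0$.
Then $T(0)^{-1}F_\lambda(z)T(z)$ commutes with $\bi$, so it is diagonal.
By~\eqref{eq:gauge} its logarithmic derivative is $\bi\,\dd z/(2\zeta)+O(1)$.
Hence
\begin{equation}
\label{eq:asymptotic}
F_\lambda(\gamma)=T(0)\exp\Big(\frac{\gamma\bi}{2\zeta}\Big)\Delta\,T(\gamma)^{-1},
\end{equation}
where $\Delta$ is diagonal, holomorphic and invertible at $\zeta=0$.

Let $\gamma\in\Lambda$, and let $M$ be the bracket in~\eqref{eq:monodromy}.
Near a slit, Lemma~\ref{lem:normal form} shows that $\psi_\gamma$ is the sum of an element of $\pi\Z$ and a holomorphic multiple of $\sqrt{R_j}$.
So $\cos\psi_\gamma$ and $\nu^{-1}\sin\psi_\gamma$ extend holomorphically across the slits.
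They are even in $\zeta$, and thus $M$ is holomorphic in $\lambda\in\C^\times$.
By~\eqref{eq:xi}, $\lambda\xi/\nu=\zeta^{1-g}\xi/r$ is skew-Hermitian on $\bbS^1$, so $M\in\mathrm{SU}(2)$ there.

Put $Y=M^{-1}F_\lambda(\gamma)$.
In the $\zeta$-gauge, $M=T(0)\exp(\psi_\gamma\bi)T(0)^{-1}$ and $\psi_\gamma=\gamma/(2\zeta)+O(\zeta)$, so $Y$ is bounded at $\zeta=0$ by~\eqref{eq:asymptotic}.
In the original gauge this says that $Y$ is holomorphic and upper triangular at $\lambda=0$.
It is unitary on $\bbS^1$, so by reflection it is holomorphic at $\infty$ too.
Therefore $Y$ is a constant diagonal element of $\mathrm{SU}(2)$.
Now $\xi(\gamma)=Y^{-1}\xi Y$, and both $\xi$ and $\xi(\gamma)$ have $B(0)>0$, which forces $Y=\pm1$.
This proves~\eqref{eq:monodromy} and shows that $\xi(\gamma)=\xi$, so $\gamma$ is a period.

Conversely, let $\gamma$ be a period.
By Lemma~\ref{lem:injective} we have $\xi(\gamma)=\xi$, so $F_\lambda(\gamma)$ commutes with $\xi$.
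As $a$ has simple roots, $\xi$ has no zeros, and $F_\lambda(\gamma)=c_1+c_2\lambda\xi$ with $c_1,c_2$ holomorphic on $\C^\times$.
The eigenvalue $\mu=c_1+ic_2\nu$ is holomorphic on $\Sigma_a\setminus\{0,\infty\}$.
It satisfies $\mu(\zeta)\mu(-\zeta)=1$, and so equals $\pm1$ at the roots of $a$.
The function $\Imag\psi_\gamma$ is odd, and by Lemma~\ref{lem:normal form} its continuation across a slit is its negative.
So it is a harmonic function on $\Sigma_a\setminus\{0,\infty\}$, and so is $\log|\mu|+\Imag\psi_\gamma$.
The latter is bounded near $0$ by~\eqref{eq:asymptotic}, since $T(\gamma)^{-1}T(0)$ is diagonal.
It vanishes over $\bbS^1$, so by reflection it is bounded near $\infty$, and hence it is zero.
Therefore $\mu e^{-i\psi_\gamma}$ is constant on $\Omega$, and the constant is $\pm1$.
Evaluation at the endpoints of the slits gives $\gamma\in\Lambda$.
\end{proof}

\begin{lemma}
\label{lem:asymmetric}
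There is a manifold $\calF\subset\calI(a)$ of dimension $g-2$ with the following property.
If $\xi,\tilde\xi\in\calF$ and $\phi$ is a Euclidean isometry of $\C$ with $u_{\tilde\xi}\circ\phi=u_\xi$, then $\xi=\tilde\xi$ and $\phi$ is a translation by an element of $\Lambda$.
\end{lemma}

\begin{proof}
The polynomial $a$ has real coefficients, $a(\epsilon^2\lambda)=a(\lambda)$, and $\epsilon^{2g}=1$.
So $\calI(a)$ is preserved by the two maps
\begin{equation}
\label{eq:action}
(A,B)\mapsto\big(\epsilon A(\epsilon^2\lambda),B(\epsilon^2\lambda)\big),
\qquad
(A,B)\mapsto\big(\overline{A(\bar\lambda)},\overline{B(\bar\lambda)}\big).
\end{equation}
They replace $u(z)$ by $u(\epsilon z)$ and $u(\bar z)$, respectively.
Indeed, by~\eqref{eq:alpha} the form $\alpha_\lambda$ of $u(\epsilon z)$ is the pullback of $\alpha_{\epsilon^2\lambda}$ conjugated by $\diag(\epsilon,1)$, and that of $u(\bar z)$ is the pullback of $\overline{\alpha_{\bar\lambda}}$.
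The same operations, with an additional factor $\epsilon$ in the first case, transform $\xi$ as in~\eqref{eq:action}.
By Lemmas~\ref{lem:injective} and~\ref{lem:monodromy}, the compact group $\hat G=(\C/\Lambda)\rtimes G$ therefore acts on $\calI(a)$ by composition of solutions with isometries, and the subgroup $\C/\Lambda$ acts freely.

By the Fej\'er--Riesz theorem there is a unique polynomial $B_0$ with $|B_0|^2=\lambda^{-g}a$ on $\bbS^1$, with $B_0(0)>0$, and with no roots in the closed unit disc.
Let $\xi_0\in\calI(a)$ be given by $(A,B)=(0,B_0)$.
By uniqueness it is fixed by $G$, so its stabilizer in $\hat G$ is exactly $G$.

We claim that $\calI(a)$ is a manifold near $\xi_0$, with $A$ as a coordinate.
The polynomials $B$ with $B(0)\in\R$ and the real trigonometric polynomials of degree at most $g$ both form spaces of dimension $2g+1$.
If $\dot B$ lies in the kernel of the derivative of $B\mapsto|B|^2$ at $B_0$, then $\dot B/B_0$ is holomorphic on the disc, imaginary on $\bbS^1$ and real at $0$, so it vanishes.
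The claim now follows from~\eqref{eq:isospectral} and the implicit function theorem.

Let $V_k$ be the real representation of $G$ on $\C$ in which the two generators act by multiplication by $\epsilon^k$ and by conjugation.
The polynomial $A$ is determined by its first $g/2$ coefficients, which are arbitrary.
So by~\eqref{eq:action} the tangent space at $\xi_0$ is $V_1\oplus V_3\oplus\dots\oplus V_{g-1}$.
The tangent space of the orbit is isomorphic to $V_1$.
Hence the normal space is isomorphic to $V=V_3\oplus\dots\oplus V_{g-1}$.
Since $3\leq2m-1\leq g-1$, it contains $V_{2m-1}$, on which $G$ acts faithfully.
So there is an open ball in $V$, arbitrarily close to $0$, that is disjoint from its images under all nontrivial elements of $G$.

By the slice theorem~\cite[Chapter~VI]{Bredon}, a neighborhood of the orbit of $\xi_0$ is equivariantly diffeomorphic to $\hat G\times_GV$.
The ball therefore gives a manifold $\calF$ of dimension $g-2$ whose points have trivial stabilizers and lie in distinct orbits.
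If $u_{\tilde\xi}\circ\phi=u_\xi$, then the linear part of $\phi$ preserves the period lattice $\Lambda$, so $\phi$ defines an element of $\hat G$.
For $\xi,\tilde\xi\in\calF$ this element is trivial.
\end{proof}

\section{Isometric Tori}
\label{sec:tori}

We can now assemble the examples.
Lemma~\ref{lem:sym points} finds $2m$ points on $\bbS^1$ such that any two of them, taken as Sym points, give the same period lattice.
Commensurable lattices would not suffice, since then only covers of the tori would be isometric.
Lemma~\ref{lem:noncongruent} shows that the resulting tori are primitive and not congruent.

\begin{lemma}
\label{lem:sym points}
Let $n\geq1$, and let $O\subset\bbS^1$ be a nonempty open arc.
There are a regular point of $\calU^n$ for which $\Pi$ is a lattice, a point $\lambda_0\in O$ with $\lambda_0^{2m}\neq1$, and a prime $\ell$, with the following property.
For every $\xi\in\calI(a)$ and any two distinct Sym points in
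\[
\{\epsilon^{2k}\lambda_0,\ \epsilon^{2k}\bar\lambda_0\mid k=0,\dots,m-1\},
\]
the set of periods of the immersion~\eqref{eq:sym} is $\ell\Lambda$.
\end{lemma}

\begin{proof}
Take a point from Theorem~\ref{thm:curves}.
Along its isoperiodic curve the lattice $\Pi_0=s\Pi$ is constant.
By Lemma~\ref{lem:marked point}, the values $q(\zeta_0)$, taken at regular points of this curve and at $\zeta_0\in\bbS^1\cap\Omega$ with $\zeta_0^2\in O$ and $\zeta_0^{4m}\neq1$, cover an open disc.
We shrink the disc so that its diameter is less than the length of every nonzero vector of $\Pi_0$.

For large primes $\ell$ there are at least $c\ell^2$ vectors $v\in\Pi_0$ with $2v/\ell$ in this disc, where $c>0$ does not depend on $\ell$.
They are distinct modulo $\ell\Pi_0$.
For $L\in G\setminus\{\pm1\}$ the determinant $\det(v,Lv)$, computed in a basis of $\Pi_0$, is a nonzero integral quadratic form in $v$.
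For large $\ell$ it has at most $2\ell$ zeros in $\Pi_0/\ell\Pi_0$.
So we can choose an odd prime $\ell$ and one of these vectors $v$ such that $v$ and $Lv$ form a basis of $\Pi_0/\ell\Pi_0$ for every $L\in G\setminus\{\pm1\}$.
We then choose the point of the isoperiodic curve and $\zeta_0$ so that $q(\zeta_0)=2v/\ell$, and put $\lambda_0=\zeta_0^2$.

The two Sym points are $\zeta_1^2\neq\zeta_2^2$ for some $\zeta_1,\zeta_2\in G\zeta_0$.
By~\eqref{eq:p symmetry} we have $q(\zeta_k)=2v_k/\ell$, where $v_k=L_kv$ for some $L_1,L_2\in G$ with $L_2\neq\pm L_1$.
Thus $v_1,v_2$ is a basis modulo $\ell$.
The pairing $\langle\gamma,v\rangle=\Real(\gamma v)/(\pi s)$ identifies $\Lambda$ with the group of homomorphisms $\Pi_0\to\Z$, and
\[
\psi_\gamma(\zeta_k)=\frac{2\pi}{\ell}\langle\gamma,v_k\rangle.
\]
As $\ell$ is odd, this lies in $\pi\Z$ only if it lies in $2\pi\Z$.
So by~\eqref{eq:monodromy}, the closing condition~\eqref{eq:closing} holds if and only if $\ell$ divides both $\langle\gamma,v_1\rangle$ and $\langle\gamma,v_2\rangle$.
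This is equivalent to $\gamma\in\ell\Lambda$.
\end{proof}

\begin{lemma}
\label{lem:noncongruent}
Fix $\vartheta$, and let $\calF$ be as in Lemma~\ref{lem:asymmetric}.
\begin{itemize}
\item[(i)] Distinct points of $\calF$ give metrics that are nowhere locally isometric.
\item[(ii)] Let $\xi\in\calF$. If $f_\beta$ and $f_{\tilde\beta}$ have congruent images, then either $\tilde\beta=\beta$, or $H=0$ and $\tilde\beta=-\beta$.
\item[(iii)] Let $\xi\in\calF$. If the periods of $f_\beta$ form a lattice $\Gamma$, then $f_\beta\colon\C/\Gamma\to\bbS^3$ is primitive.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\phi$ be an isometry from a disc with the metric of $\xi\in\calF$ to an open set with the metric of $\tilde\xi\in\calF$.
It preserves $K$, so by~\eqref{eq:forms} it satisfies $u_{\tilde\xi}\circ\phi=u_\xi$ and preserves $|\dd z|^2$.
Thus it extends to a Euclidean isometry, and $u_{\tilde\xi}\circ\phi=u_\xi$ on $\C$ by analyticity.
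By Lemma~\ref{lem:asymmetric}, $\xi=\tilde\xi$ and $\phi$ is a translation in $\Lambda$.
This proves (i).

For (ii), suppose that an isometry $\Psi$ of $\bbS^3$ maps the image of $f_\beta$ to that of $f_{\tilde\beta}$.
Cover $\C$ by countably many closed discs, on a neighborhood of each of which $f_{\tilde\beta}$ is an embedding.
By Baire's theorem, $\Psi\circ f_\beta$ maps some open disc into the image of one of them.
There $\Psi\circ f_\beta=f_{\tilde\beta}\circ\phi$ for a local isometry $\phi$, which we have just seen is a translation in $\Lambda$.
So the second fundamental forms of $f_\beta$ and $f_{\tilde\beta}$ agree up to sign, and (ii) follows from~\eqref{eq:forms}.

For (iii), suppose that two disjoint nonempty open sets of $\C/\Gamma$ have the same image.
The same argument gives $\gamma\in\Lambda\setminus\Gamma$ such that $f_\beta(z+\gamma)=f_\beta(z)$ on a disc.
By analyticity $\gamma$ is a period, which is a contradiction.
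\end{proof}

\begin{theorem}
\label{thm:minimal}
For every $n\geq1$ there is a $(4n-2)$-dimensional family of pairwise nonisometric conformal metrics on a square torus, each of which has two primitive isometric minimal immersions into $\bbS^3$ whose images are not congruent.
The ratio of the Hopf differentials of the two immersions can be chosen in any nonempty open arc of $\bbS^1$.
\end{theorem}

\begin{proof}
Take $m=2$ and $\vartheta=\pi/2$.
Choose $a$, $\lambda_0$ and $\ell$ by Lemma~\ref{lem:sym points}, and let $\xi$ range over the manifold $\calF\subset\calI(a)$, which has dimension $4n-2$.
For $\beta=i\lambda_0$ the Sym points are $\pm\lambda_0$, and for $\tilde\beta=i\bar\lambda_0$ they are $\pm\bar\lambda_0$.
So $f_\beta$ and $f_{\tilde\beta}$ both have the period lattice $\ell\Lambda$.
By~\eqref{eq:forms} they are minimal and induce the same metric on the square torus $\C/\ell\Lambda$.
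The ratio of their Hopf differentials is $\beta/\tilde\beta=\lambda_0^2$, which lies in the given arc for a suitable choice of $O$.
It differs from $\pm1$, so Lemma~\ref{lem:noncongruent} gives the remaining claims.
\end{proof}

\begin{theorem}
\label{thm:cmc}
Let $n\geq1$.
\begin{itemize}
\item[(i)] There is a $(6n-2)$-dimensional family of pairwise nonisometric conformal metrics on a hexagonal torus, each of which has six primitive isometric immersions into $\bbS^3$ with mean curvature $1/\sqrt3$ and pairwise noncongruent images.
\item[(ii)] Every nonempty open interval contains a number $H$ for which the same holds with three immersions of mean curvature $H$.
\end{itemize}
\end{theorem}

\begin{proof}
Take $m=3$ and apply Lemmas~\ref{lem:sym points} and~\ref{lem:noncongruent} as before.
For (i) let $\vartheta=\pi/3$.
For each of the six points $\lambda$ of Lemma~\ref{lem:sym points}, the immersion $f_\beta$ with $\beta=\epsilon\lambda$ has the Sym points $\lambda$ and $\epsilon^2\lambda$.
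These six values of $\beta$ are distinct, and $H=\cot(\pi/3)\neq0$.
For (ii) choose $O$ so that $\lambda_0=e^{i\vartheta}$ with $\vartheta\in(0,\pi)$ and with $\cot\vartheta$ a nonzero point of the interval.
For $\beta=1,\epsilon^2,\epsilon^4$ the Sym points $\beta\bar\lambda_0$ and $\beta\lambda_0$ are again among the six points.
\end{proof}

The two minimal tori of a pair cannot be joined by isometric minimal immersions in $\bbS^3$, but they can be in a larger sphere.

\begin{corollary}
There is a nonflat torus with a continuous family of isometric minimal immersions into $\bbS^7$, no two of which differ by an isometry of $\bbS^7$.
\end{corollary}

\begin{proof}
Let $f,\tilde f$ be a pair from Theorem~\ref{thm:minimal}, and consider $(\cos\tau\,f,\sin\tau\,\tilde f)$ for $0\leq\tau\leq\pi/2$.
These maps all induce the same metric, which is not flat because $u\not\equiv0$.
Their components are eigenfunctions of the Laplacian with eigenvalue $2$, so they are minimal.
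If two of them differed by an isometry, then $\langle f(z_1),f(z_2)\rangle=\langle\tilde f(z_1),\tilde f(z_2)\rangle$ for all $z_1,z_2$, and $f$ and $\tilde f$ would be congruent.
\end{proof}

\section{The Exceptional Mean Curvatures}
\label{sec:countable}

Call $H\in\R$ \emph{exceptional} if some Riemannian torus has two isometric immersions into $\bbS^3$ with constant mean curvature $H$ and noncongruent images.
In this section we show that exceptional values are rare.
The reason is that a spectral curve has no deformations that preserve the closing conditions at three points.
The proof uses the Whitham equations and the Fermi curve in the manner of Carberry and Schmidt~\cite[Section~4]{CSb}.
No symmetry is assumed here.

\begin{theorem}
\label{thm:countable}
The set of exceptional $H$ is countable and dense in $\R$, and it contains $0$ and $\pm1/\sqrt3$.
\end{theorem}

\begin{proof}
Reversing the normal changes the sign of $H$.
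So by Theorems~\ref{thm:minimal} and~\ref{thm:cmc}, only countability remains to be shown.

Let $H=\cot\vartheta$ be exceptional.
The Hopf differentials of the two immersions are nonzero constant multiples of $\dd z^2$, and by the Gauss equation they have the same modulus.
After scaling $z$, the fundamental theorem of surface theory shows that the immersions are congruent to $f_\beta$ and $f_{\tilde\beta}$ for one doubly periodic solution $u$.
Exchanging the two Sym points replaces $f_\beta$ by the congruent immersion $f_\beta^{-1}$, so the two unordered pairs of Sym points are different.
Hence there are distinct $\lambda_1,\lambda_2,\lambda_3\in\bbS^1$ with $\lambda_2/\lambda_1=e^{2i\vartheta}$, at each of which $F_\lambda(\gamma)=\pm1$ for all $\gamma$ in the lattice of the torus.

By (S2) we obtain, for some $g$, a tuple $(a,b_1,b_2,\lambda_1,\lambda_2,\lambda_3)$ with the following properties.
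The polynomial $\lambda a$ has degree $2g+1$ and simple roots, none of which is one of the three distinct points $\lambda_j$.
The forms $\dd q_k=b_k\,\dd\lambda/(\lambda\nu)$ have double poles at $0$ and $\infty$, where $b_2/b_1$ takes different values.
Their integrals over all cycles, and over paths joining the two points above each $\lambda_j$, lie in $2\pi i\Z$.
The complex tuples with these properties form an analytic subset of an open set in a vector space, and so a countable union of connected manifolds.
It suffices to show that $\lambda_2/\lambda_1$ takes countably many values on each of these manifolds.

Consider a smooth path in one of them.
Let $q_k$ be the multivalued primitive that has an odd branch near $\lambda=0$, and let a dot denote the derivative along the path at fixed $\lambda$.
As the periods are constant, $\dot q_k$ is a single-valued odd meromorphic function, with at most simple poles at the branch points and no other poles.
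So $\omega=\dot q_1\,\dd q_2-\dot q_2\,\dd q_1$ is a rational form in $\lambda$.
Near a root $\eta$ of $a$ the function $\dot q_k+\dot\eta\,\partial_\lambda q_k$ is holomorphic, so $\omega$ has no pole there.
Counting orders at $0$ and $\infty$ gives $\omega=Q(\lambda)\,\dd\lambda/\lambda^2$ for a polynomial $Q$ of degree at most $2$.
The values of $q_k$ above $\lambda_j$ lie in $\pi i\Z$, so $\dot q_k+\dot\lambda_j\,\partial_\lambda q_k=0$ there, and $Q(\lambda_j)=0$.
Hence $\omega=0$.

Near $\lambda=0$ we may write $q_2$ as a function of the local coordinate $1/q_1$, and $\omega=0$ says that this function does not change along the path.
The same then holds for the meromorphic functions $y_1=\dd q_2/\dd q_1$ and $y_2=\dd y_1/\dd q_1$.
So $(y_1,y_2)$ maps all the curves $\Sigma_a$ of our manifold onto one irreducible algebraic curve.
Let $\Sigma$ be its normalization.
The form $\dd q_1=\dd y_1/y_2$ is the pullback of a fixed form on $\Sigma$.

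We claim that $\Sigma_a\to\Sigma$ has degree one.
At a ramification point, a pulled back form cannot have a pole of order exactly two, so the map is unramified at $0$.
Any other point with the same image is a pole of $\dd q_1$, and hence is $\infty$.
This is excluded by $y_1(0)\neq y_1(\infty)$, which proves the claim.

Thus all the curves are identified with $\Sigma$ in a way that preserves $0$, $\infty$ and $q_1$.
The function $\lambda$ is determined up to a constant factor by its divisor.
The set of points of $\Sigma$ at which $q_1\in\pi i\Z$ is countable, and it contains the points above $\lambda_1$ and $\lambda_2$.
Therefore $\lambda_2/\lambda_1$ takes only countably many values.
\end{proof}

We close with two questions that our construction does not answer.
The tori of Theorem~\ref{thm:minimal} have self-intersections, as they must by Brendle's theorem~\cite{Brendle}, and we do not know whether embedded minimal surfaces of higher genus in $\bbS^3$ are determined by their metric.
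We also obtain no isometric CMC tori in $\R^3$.
There one must in addition have $\dd p=\dd p^*=0$ at the Sym point, and the two parameters of Lemma~\ref{lem:marked point} are already used up by the rationality conditions.

\end{document}
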